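\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
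\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bs}{Bs}

\title{K-stability of Fano manifolds of fixed coindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, once the coindex is fixed, every Fano manifold of sufficiently large dimension admits a K\"ahler--Einstein metric, and is K-stable unless it is a projective space or a quadric. Thus the Odaka--Okada conjecture fails in only finitely many deformation families of each coindex. We show that these manifolds are weighted complete intersections, and that a smooth family of them has no second K-semistable filling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The index of an $n$-dimensional Fano manifold $X$ is the largest integer $r$ such that $-K_X\sim rH$ for a line bundle $H$, and its coindex is $\sigma=n+1-r$. Projective spaces and quadrics are the manifolds of coindex $0$ and $1$. Those of coindex $2$ and $3$ were classified by T.~Fujita and Mukai (see \cite{IP99}).

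Odaka and Okada conjectured that Fano manifolds of Picard number one are K-semistable \cite{OO13}. K.~Fujita found counterexamples already in coindex two, namely the quintic del Pezzo fourfold and fivefold \cite{Fuj17}. This leaves the question of whether such examples can occur in arbitrarily large dimension when the coindex is fixed.

The question contains the large index range of the conjecture that smooth Fano hypersurfaces and complete intersections are K-polystable (see \cite[Section 2.1]{XZ26} and \cite{CDD26}). Most work on that conjecture concerns small index. Hypersurfaces of index one and two are treated in \cite{Fuj19} and \cite{AZ22}, those with $n\geq r^3$ in \cite{AZ23}, and weighted hypersurfaces of index at most two in \cite{CFST26}. Intersections of two quadrics and various Galois covers are treated in \cite{AGP06} and \cite{LZ22}; see \cite{Hu26} and \cite{LX26} for further recent cases. For arbitrary multidegree, Campo, DeVleming and Duarte Guerreiro proved that the \emph{general} Fano complete intersection is K-polystable \cite{CDD26}.

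We answer the question for every coindex, with no generality assumption on $X$ and no assumption on the linear system $|H|$.

\begin{thm}\label{main}
For every $\sigma\geq0$ there is $n_0(\sigma)$ such that every Fano manifold $X$ of coindex $\sigma$ and dimension $n\geq n_0(\sigma)$ admits a K\"ahler--Einstein metric. If $\sigma\geq2$, then $X$ is K-stable. In particular, only finitely many deformation families of Fano manifolds of coindex $\sigma$ contain a member which is not K-polystable.
\end{thm}

Fujita's examples show that a lower bound on $n$ is necessary. We do not estimate $n_0(\sigma)$, and we make no claim about complete intersections of small dimension. The theorem is the combination of the next two results.

\begin{thm}\label{main:wci}
Fix a type as in Definition~\ref{def:wci}, other than that of a projective space or a quadric. Every smooth weighted complete intersection of this type and of sufficiently large dimension is K-stable.
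\end{thm}

\begin{thm}\label{main:structure}
For every $\sigma$ there is a finite set of types such that every Fano manifold of coindex $\sigma$ and sufficiently large dimension is a smooth weighted complete intersection of one of these types.
\end{thm}

\noindent\textbf{Strategy of proof.}
Theorem~\ref{main:structure} follows from a bound on $h^0(X,mH)$, obtained from the lines on $X$. For Theorem~\ref{main:wci}, we compare a smooth family $\cX$ over a disc with a second filling $\cX'$ whose central fiber has large stability threshold. That fiber defines a valuation $v$, and we show in four steps that $v$ is the order of vanishing along the central fiber of $\cX$.
\begin{itemize}
\item[(1)] An estimate on Newton--Okounkov bodies shows that the residues of the linear forms satisfy only boundedly many independent algebraic relations.
\item[(2)] This allows us to restrict $v$ to a linear subspace of bounded dimension. We choose the subspace so that each equation contains a Fermat polynomial in separate variables.
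\item[(3)] A Ding-type invariant $D(v)$ does not increase when we restrict, or when we discard the Fermat variables together with the equations. What remains is a weighted polynomial ring. There $D$ is nonnegative and controls the size of the equations.
\item[(4)] For large $n$, this control and the smoothness of $\cX$ force all coordinates of degree one to have the same value under $v$.
\end{itemize}

\noindent\textbf{Outline of the paper.}
Section~\ref{sec:prelim} collects the results that we quote. Sections~\ref{sec:val} and~\ref{sec:weighted} carry out step (3), and Section~\ref{sec:fermat} carries out step (2). Section~\ref{sec:stab} contains steps (1) and (4) and the proof of Theorem~\ref{main:wci}. Theorems~\ref{main:structure} and~\ref{main} are proved in Section~\ref{sec:structure}.

\section{Preliminary results}\label{sec:prelim}
Varieties are defined over $\bC$ unless stated otherwise. The letter $C$ denotes a positive constant which may change from line to line. It depends only on the data fixed in the statement at hand, and never on $n$ or on a valuation.

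\subsection{Stability thresholds}
For a projective klt variety $X$ and an ample $\bQ$-Cartier divisor $H$, set $\delta(X,H)=\inf_E A_X(E)/S_H(E)$, where $S_H(E)$ is the expected vanishing order of $H$ along a divisor $E$ over $X$. If $-K_X\sim_\bQ rH$, then $X$ is K-semistable exactly when $\delta(X,H)\geq r$. We use the following facts; \cite{Xu25} is a general reference.
\begin{itemize}
\item[(K1)] The largest order $S_m(E)$ of an $m$-basis type divisor along $E$ is attained by any basis compatible with $E$, and it tends to $S_H(E)$. For $\epsilon>0$ and large divisible $m$, we have $S_m\leq(1+\epsilon)S_H$ for all $E$. Every effective $\Gamma\sim_\bQ H$ has $\ord_E\Gamma\leq(\dim X+1)S_H(E)$ \cite{BJ20}.
\item[(K2)] In $\bQ$-Gorenstein families, $\delta$ is lower semicontinuous \cite{BL22} and K-semistability is open \cite{BLX22,Xu20}.
\item[(K3)] A $\bQ$-Fano variety which is not K-stable has a nontrivial special test configuration whose associated divisor satisfies $A_X(E)\leq rS_H(E)$, and whose central fiber satisfies $\delta(X_0,H)\geq\min\{\delta(X,H),r\}$ \cite{BLZ22,LXZ22}.
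\item[(K4)] A family of K-semistable $\bQ$-Fano varieties over a punctured curve has a K-semistable filling after a finite base change \cite{BHLLX21,LXZ22}.
\item[(K5)] K-semistability of log Fano pairs is preserved in both directions by crepant finite Galois covers \cite{LZ22,Zhu21}.
\end{itemize}
We also use that two filtrations, or two lattices, of a vector space admit a common compatible basis.

\subsection{Weighted complete intersections}
\begin{defn}\label{def:wci}
A \emph{type} consists of integers $a_1,\dots,a_s\geq2$ and $2\leq d_1\leq\dots\leq d_c$. A \emph{smooth weighted complete intersection} of this type is
\[
X=\Proj\bC[x_1,\dots,x_N,y_1,\dots,y_s]/(f_1,\dots,f_c),\qquad \deg x_i=1,\quad\deg y_k=a_k,
\]
where $f_j\in(x,y)^2$ has degree $d_j$, the $f_j$ form a regular sequence, and the punctured affine cone is smooth with free $\bG_m$-action.
\end{defn}
Then $H=\cO_X(1)$ is a line bundle, $n+1=N+s-c$, and $-K_X=rH$ with $r=N+\sum a_k-\sum d_j$. The number $\sigma=n+1-r$ depends only on the type. We need a standard form of Zak's theorem on tangencies.

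\begin{lem}\label{lem:zak}
Let $V\subseteq\bC^N$ be a linear subspace. The set of points of $X$ at which $df=(df_1,\dots,df_c)$ is not surjective on $V\oplus\bC^s$ has dimension less than $\operatorname{codim}V$.
\end{lem}
\begin{proof}
Inside $\bP(\bigoplus\cO_X(d_j-1))$, consider the closed set of pairs $(x,[\lambda])$ such that $\sum\lambda_jdf_j$ vanishes on $V\oplus\bC^s$ at $x$. The remaining $\operatorname{codim}V$ partial derivatives are sections of the ample bundle $\cO(1)$. They have no common zero on this set, since the punctured cone is smooth.
\end{proof}

\section{Valuations on complete intersection cones}\label{sec:val}
Let $\kk$ be algebraically closed of characteristic zero, and let $K=\kk((t))$, with valuation $\val$ and valuation ring $O$. We freely pass to finite extensions of $K$. This multiplies all the invariants below by the same factor.

\subsection{The invariants $A$, $\Sigma$ and $D$}
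A \emph{presented ring} is a domain $R=K[x]/(f_1,\dots,f_c)$, given with its positively graded variables and its homogeneous regular sequence. Its residue form $\Omega$ is defined by $\Omega\wedge df_1\wedge\dots\wedge df_c=dx$.

\begin{defn}
A \emph{model valuation} on $R$ is a graded $\bZ$-valued valuation $v$ extending $\val$ such that $\bar R=\{v\geq0\}/\{v>0\}$ has transcendence degree $\dim R$ over $\kk$.
\end{defn}
Equivalently, $v=\ord_E$, where $E$ is the irreducible special fiber of a smooth $\bG_m$-equivariant $O$-scheme $\cU$ whose generic fiber is open in $\Spec R$. We shrink $\cU$ when convenient. By Abhyankar's inequality, $v$ restricts to a model valuation on finitely generated graded subrings.

For a differential form $\alpha$, let $v(\alpha)$ be its order along $E$ as a relative form. Then $v(dg)\geq v(g)$, and pulling back a form from a subring does not decrease its order. We set
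\[
A(v)=v(\Omega).
\]

Let $\cB$ be a homogeneous basis of $R$. After lifting it to $K[x]$, the products $f^\beta b$ with $b\in\cB$ form a basis of $K[x]$. Let $e_m$ be the valuation of its determinant in degree $m$ with respect to the monomials; this does not depend on the lifts. Put
\[
P_\cB(\tau)=\sum_{b\in\cB}v(b)\tau^{\deg b}-\prod_j(1-\tau^{d_j})\sum_me_m\tau^m .
\]
A change of basis in degree $m$ by a matrix $G$ subtracts $\val(\det G)\tau^m$ through the second term. Hence every coefficient of $P_\cB$ is largest when $\cB$ is \emph{orthonormal}, that is, an $O$-basis of $\{v\geq0\}$. Call the resulting series $P_v$. With $H_R$ the Hilbert series of $R$, define
\[
\Sigma(v)=\limsup_{\tau\nearrow1}\frac{(1-\tau)P_v(\tau)}{H_R(\tau)},\qquad D(v)=A(v)-\Sigma(v).
\]
Thus $\Sigma$ is $\dim R$ times an expected vanishing order. Each ring that we meet acquires a reduced and irreducible complete intersection reduction after its variables and equations are rescaled by powers of $t$. Divisorial valuations have linear growth, so $v$ differs from the corresponding Gauss valuation by $O(\deg)$. Therefore $P_v$ converges for $|\tau|<1$ and $\Sigma(v)$ is finite.

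The invariants are unchanged by $O$-linear changes of variables and by \emph{triangular modifications} $f_j\mapsto f_j+\sum_{k<j}h_{jk}f_k$. If $x_i=t^{w_i}z_i$ for variables of degree one, the invariants of the two presentations satisfy
\begin{equation}\label{eq:scale}
A_x=A_z+\sum w_i,\qquad\Sigma_x=\Sigma_z+\sum w_i .
\end{equation}

We will also pass to \emph{generic fibers}. Let $R=R'[y]$ be a polynomial extension and $v'=v|_{R'}$. Embed the valued field $\Frac R'$ into $K'=\kk'((t))$, where $\kk'$ is an algebraic closure of its residue field. Base change of a smooth model extends $v$ to $K'[y]$. Homogenize it with a new variable $y_0$ of degree one and value zero. The result is a model valuation over $K'$ with $A=A(v)-A(v')$.

\subsection{Restriction and projection}
The first lemma is a form of the adjunction of Abban and Zhuang \cite{AZ22}.

\begin{lem}\label{lem:restrict}
Let $\ell_1,\dots,\ell_k$ be variables of degree one with $v(\ell_i)\geq0$. Assume that their residues vanish at $e\in E$ with independent differentials, and that $R'=R/(\ell)$ is a domain of dimension $\dim R-k$. Let $v'$ be the order along the component $E'\ni e$ of $\{\bar\ell=0\}\subseteq E$. If $t^{-A(v)}\Omega$ does not vanish at $e$, then $A(v')=A(v)$ and $D(v')\leq D(v)$.
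\end{lem}
\begin{proof}
Near $e$, the subscheme $\{\ell=0\}\subseteq\cU$ is a smooth model for $R'$. Since $\Omega=\pm\Omega'\wedge d\ell$ along it, $A(v')=A(v)$.

Filter $R$ by the leading monomial in $\ell$, for an order refining the degree. The associated graded ring is $R'[\ell]$. Choose an orthonormal basis compatible with this filtration. For each $\alpha$, the elements with leading term $\ell^\alpha b$ give a basis $\cB_\alpha=\{b\}$ of $R'$. We have $v'(b)\geq0$, because $t,\ell_1,\dots,\ell_k$ are part of a regular system of parameters at $e$. The determinants defining $P_v$ are block triangular, so coefficientwise
\[
P_v\leq\sum_\alpha\tau^{|\alpha|}P_{\cB_\alpha}\leq P_{v'}/(1-\tau)^k.
\]
As $H_R=H_{R'}/(1-\tau)^k$, we get $\Sigma(v)\leq\Sigma(v')$.
\end{proof}

\begin{lem}\label{lem:project}
Let $R=R'[p]$ with $\deg p=a$, and put $v'=v|_{R'}$ and $u=A(v)-A(v')$. Then $v(\partial_pg)\geq v(g)-u$ for all $g$, and $\Sigma(v)\leq\Sigma(v')+u/a$. In particular $u\geq v(p)$, and $D(v)\geq D(v')$ if $a=1$.
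\end{lem}
\begin{proof}
The first claim follows from $dg\wedge\Omega'=\pm\partial_pg\cdot\Omega$. Hence $v(g)\leq v'(b)+ku$ if $g$ has leading term $bp^k$. Using an orthonormal basis compatible with the degree in $p$, we obtain as above
\[
P_v\leq\sum_{k\geq0}\tau^{ak}(P_{v'}+kuH_{R'}).\qedhere
\]
\end{proof}

The same identity applies on a standard graded ring $K[z]$ with $v(z_i)\geq0$, and shows that each $\partial/\partial z_i$ lowers $v$ by at most $A(v)$. Differentiating a form down to its coefficients gives
\begin{equation}\label{eq:izumi}
\omega\leq v\leq\omega+A(v)\deg,
\end{equation}
where $\omega$ is the Gauss valuation.

\subsection{Quantitative stability of projective space}
The \emph{linear part} of a model valuation $v$ on a standard graded polynomial ring is the Gauss valuation in a $v$-orthonormal basis of the linear forms.

\begin{prop}\label{prop:gain}
Fix $M$. Let $v$ be a model valuation on $K[z_1,\dots,z_M]$ with linear part $\omega$. Then $D(v)\geq0$ and $\omega\leq v\leq\omega+CD(v)\deg$.
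\end{prop}
\begin{proof}
By \eqref{eq:scale}, we may assume that the $z_i$ are orthonormal. Lemma~\ref{lem:project} gives $D(v)\geq0$. By \eqref{eq:izumi}, it remains to prove $A(v)\leq CD(v)$. Write $p=z_M$ and $z'=(z_1,\dots,z_{M-1})$. Let $v'$ and $u\geq0$ be as in Lemma~\ref{lem:project}, and put $\epsilon=A(v')$. We claim that a form $g$ of degree $m$ with leading term $bp^k$ satisfies
\begin{equation}\label{eq:half}
v(g)\leq v'(b)+m(u+\epsilon)/2 .
\end{equation}

Extend $v$ to an algebraic closure and write $g=b\prod(p-\rho_i)$. Since $v(\partial_p^jg)\geq v(g)-ju$, the Newton polygon of the Taylor expansion at $p$ gives $v(p-\rho_i)\leq u$. So \eqref{eq:half} holds unless more than $m/2$ roots satisfy $v(p-\rho_i)>0$, which we now assume.

For a linear form $\ell(z')$ and $\lambda\in\bQ$, expand $g=\sum g_j(p-\ell)^j$ and put
\[
\Phi(\ell,\lambda)=\min_j\{\omega(g_j)+j\lambda\}-m\lambda/2.
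\]
We have $v(p-\ell)\leq0$, so more than $m/2$ roots satisfy $v(\rho_i-\ell)\leq0$. Considering both signs of $\lambda$, we find
\[
\Phi(\ell,\lambda)\leq v'(b)+\sum_i\min\{\lambda,v(\rho_i-\ell)\}-m\lambda/2\leq v'(b).
\]
For fixed $\ell$, the maximum of $\Phi$ lies in $\frac1{2\cdot m!}\bZ$. Hence $\Phi$ attains its maximum $\Phi_0$ at some $(\ell,\lambda)$.

Regard the normalized reduction of $\sum g_jt^{j\lambda}T^j$ as a binary form of degree $m$ over $\kk(z')$. It has no root of multiplicity greater than $m/2$. For $0$ and $\infty$, this is maximality in $\lambda$. If $\lambda\notin\bZ$, the other roots are permuted freely by a nontrivial group of roots of unity. If $\lambda\in\bZ$, such a root comes from a factor of degree one in $\kk[z',T]$, and changing $\ell$ moves it to $0$.

By Hilbert's description of the null cone, some invariant $I$ of binary forms, of degree $e>0$, does not vanish on this reduction. The invariant is unchanged by translation and is isobaric of weight $em/2$. Thus $I(g)\in K[z']$ has degree $em/2$ and $\omega(I(g))=e\Phi_0$. Computing $I(g)$ from the Taylor coefficients at $p$ gives $v(I(g))\geq e(v(g)-mu/2)$. Now \eqref{eq:izumi} for $v'$ proves \eqref{eq:half}.

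By \eqref{eq:half}, we may replace $ku$ by $ku-m(u-2\epsilon)/4$ in the proof of Lemma~\ref{lem:project} whenever $k\geq3m/4$. These basis elements have asymptotic proportion $4^{1-M}$. Therefore
\[
u\leq2A(v')+C(D(v)-D(v')),
\]
and we conclude by induction on $M$.
\end{proof}

\subsection{Discarding a Fermat equation}
\begin{prop}\label{prop:discard}
Let $R=R'[\zeta_1,\dots,\zeta_\nu]/(\sum\zeta_i^d+\varphi)$, where $\deg\zeta_i=1$, $d\geq2$ and $\varphi\in R'_d$. Let $v$ be a model valuation with $v(\zeta_i)\geq0$, and let $v'=v|_{R'}$. Write $\nu-k$ for the transcendence degree of the residues $\bar\zeta_i$ over $\Frac\bar R'$. If $\nu\geq(2d+1)(k+1)$, then $A(v)\geq A(v')$ and $D(v)\geq D(v')$.
\end{prop}
\begin{proof}
We use induction on $k\geq1$. If $k=1$, then $\bar\zeta$ is the generic point of the irreducible hypersurface $\sum\zeta_i^d+\bar\varphi=0$. Multiplying an orthonormal basis of $R'$ by the monomials $\zeta^\alpha$ with $\alpha_1<d$ gives an orthonormal basis of $R$. Hence $P_v/H_R=P_{v'}/H_{R'}$. Also $\Omega=\pm\Omega'\wedge d\zeta_2\wedge\dots\wedge d\zeta_\nu/(d\cdot\zeta_1^{d-1})$, so $A(v)=A(v')$.

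Let $k\geq2$. Choose a homogeneous transcendence basis $b$ of $\bar R'$ and a general point $e\in E$. Put $\zeta^0=\bar\zeta(e)$, and let $T\subseteq\kk^\nu$ be the image of $\ker d_eb$ under $d_e\bar\zeta$. It has codimension $k$, and it is annihilated by $\theta_0=\sum\alpha_i\,d\zeta_i$, where $\alpha_i=(\zeta_i^0)^{d-1}$.

Choose a set $J$ of $k$ indices such that $T\to\kk^{J^c}$ is bijective. The residues $\bar\zeta_i$ with $i\notin J$ are algebraically independent, so their $d$-th powers take distinct nonzero values at $e$. The annihilator of $T$ has a basis $\theta_i$ ($i\in J$), where $\theta_i-d\zeta_i$ involves only indices outside $J$. Then $\theta_0=\sum_{i\in J}\alpha_i\theta_i$.

There are $i_0\in J$ and $i_1\notin J$ such that $\theta_{i_0}$ and $\theta_0$ are independent on $\kk^{\{i_0,i_1\}}$. Otherwise $\alpha_i\theta_i=\theta_0$ on $\kk^{J^c}$ for all $i\in J$, and summing gives $k=1$. Enlarge $\{i_0,i_1\}$ by indices outside $J$ to a set $I$ with $|I|=2d+1$ and $\sum_{i\in I}(\zeta_i^0)^d\neq0$. Consider the equations
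\begin{equation}\label{eq:null}
\sum_{i\in I}(\zeta_i^0)^{d-l}p_i^l=0\qquad(1\leq l\leq d)
\end{equation}
on $\kk^I$. By the Vandermonde determinant, their Jacobian has rank $d$ unless the ratios $p_i/\zeta_i^0$ with $i\neq i_0$ take fewer than $d$ values. That locus has dimension at most $d$. So \eqref{eq:null} defines a reduced complete intersection, and the only linear forms vanishing on it are the multiples of $\theta_0$. Choose a solution $p^0$ with $\theta_{i_0}(p^0)\neq0$.

The subspace $\Pi=\kk^{I^c}\oplus\kk\zeta_I^0\oplus\kk p^0$ contains $\zeta^0$, and $T+\Pi=\kk^\nu$. On $\Pi$, the polynomial $\sum\zeta_i^d$ is a Fermat polynomial in $\nu-2d$ variables which does not involve the coordinate $p$ along $p^0$. Restrict to $\Pi$ by Lemma~\ref{lem:restrict}, and then drop $p$ by Lemma~\ref{lem:project}. Neither step increases $A$ or $D$.

The valuation on $R'$ is unchanged. Indeed, $b$ remains algebraically independent on $E'$, so $\bar R'$ injects into $\kk(E')$. Finally $p^0\notin T$, so the image of $T\cap\Pi$ in $\Pi/\kk p^0$ has codimension $k-1$. Hence $k$ has decreased, and the induction hypothesis applies.
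\end{proof}

\section{Variables of higher weight}\label{sec:weighted}
Fix a type. In this section we extend Proposition~\ref{prop:gain} to weighted polynomial rings. Weighted projective spaces are usually K-unstable, so we have to use the equations.

\subsection{A stable pair on weighted projective space}
Let $s\geq1$ and $\theta=\sum(a_k-1)$. For a $\bG_m$-invariant prime divisor $E$ over $\kk^s\setminus0$, let $A(E)$ be its log discrepancy and $S(E)$ the expected vanishing order of $\cO(1)$ on $\bP=\Proj\kk[y]$.

\begin{lem}\label{lem:pair}
Let $\ff\subset\kk[y]$ be generated by forms of degree $e$. Assume that $\bG_m$ acts freely on $V(\ff)\setminus0$. Then for every $E$,
\[
A(E)\geq\tfrac\theta e\ord_E\ff+(s+\tfrac12)S(E).
\]
\end{lem}
\begin{proof}
Let $m$ be large and divisible. Let $\lambda$ be the largest number such that
\[
\Delta_\Gamma=\lambda\bigl(\tfrac\theta e\cdot\ff+(s+\tfrac12)\Gamma\bigr)
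\]
is log canonical on $\kk^s\setminus0$ for all $m$-basis type divisors $\Gamma$. It suffices to rule out $\lambda<1$.

Every $\Gamma$ degenerates to the divisor of the monomial basis, whose coefficients tend to $1/(sa_k)$. Hence all lc centers of the pairs $\Delta_\Gamma$ lie in $V(\ff)$. Choose a center $\hat Z$ which is minimal among those of all the $\Delta_\Gamma$, and an lc place $E$ over it. Then $E$ is an lc place whenever the basis is compatible with $E$. The variety $Z=\hat Z/\bG_m$ lies in the smooth locus of $\bP$, and $H=\cO(1)|_Z$ is a line bundle. Fix $m_0$, independent of $m$, such that $\cO(m_0)$ is very ample.

First take the basis to be compatible with $E$ and with a general form of degree $m_0$. The divisor of this form accounts for degree $1/s+o(1)$ in $\Gamma$. Removing it leaves a pair of degree less than $\theta+s=\sum a_k$. This pair is log canonical on all of $\kk^s$, and the closure of $\hat Z$ is a minimal lc center of it. Minimal lc centers are normal \cite{Kaw97}. So $\bigoplus_jH^0(Z,jH)$ is a quotient of $\kk[y]$, and therefore
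\begin{equation}\label{eq:nosection}
H^0(Z,H)=0.
\end{equation}
In particular $z=\dim Z\geq1$.

Next let $L$ be the intersection of $z$ general hypersurfaces of degree $m_0$, and take the basis to be compatible with $E$ and with the order along $L$. Then $\Delta_\Gamma$ has multiplicity
\[
\mu\geq\lambda(s+\tfrac12)\frac z{sm_0}-o(1)
\]
along $L$. Replace $\ff$ by a general $\bQ$-divisor and blow up $L$ near $Z$. The strict transform $\tilde Z$ is an lc center of the strict transform of $\Delta_\Gamma$. By adjunction \cite{FH23}, the restriction of the log canonical class to a normal lc center is its canonical class, plus an effective divisor, plus the pushforward of a nef divisor. It follows that
\[
(K_\bP+\Delta_\Gamma)|_Z-K_Z-\mu\sum_{x\in Z\cap L}e_x
\]
has nonnegative degree on a general fiber of $\tilde Z\to\bP^{z-1}$. Here $e_x$ is the fiber of $\tilde Z$ over $x$. Since $Z\cap L$ has $m_0^zH^z$ points,
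\[
\frac{K_Z\cdot H^{z-1}}{H^z}\leq\lambda\Bigl(\theta+(s+\tfrac12)\frac{s-z}s\Bigr)-\sum a_k+o(1)\leq-z+\tfrac12+o(1).
\]
So $(Z,H)$ has sectional genus at most zero. By H\"oring's theorem \cite{Hor10}, a normal polarized variety with this property has $\Delta$-genus zero, that is, $h^0(Z,H)=z+H^z$. This contradicts \eqref{eq:nosection}.
\end{proof}

\subsection{The weighted estimate}
\begin{prop}\label{prop:weighted}
Fix $M$, and let $B=K[z_1,\dots,z_M,y]$ with $\deg z_i=1$. Let $\varphi_j\in B$ have degree $d_j$. Assume that $\varphi_j(0,y)\in O[y]$, and that $\bG_m$ acts freely on the nonzero common zeros of their reductions. Let $v$ be a model valuation on $B$ such that the $z_i$ are orthonormal and $v(\varphi_j)\geq0$. Put $D=D(v)$. Then:
\begin{itemize}
\item[(a)] $D\geq0$ and $A(v)\geq-CD$.
\item[(b)] There are homogeneous variables $y'_k=y_k-h_k$, with $h_k$ a polynomial in variables of lower degree, such that $v(y'_k)\geq-CD$ and all coefficients of the $\varphi_j$ in $(z,y')$ have valuation at least $-CD$.
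\item[(c)] If $\varphi_j\in O[x,y]$ for another basis $x$ of the linear forms, then $h_k\in O[x,y]$.
\end{itemize}
\end{prop}
\begin{proof}
For $s=0$ this is Proposition~\ref{prop:gain}. Let $1=b_0<b_1<\dots<b_l$ be the degrees of the variables. Let $B_i$ be the subring generated by the variables of degree at most $b_i$, and let $s_i$ be the number of $y$-variables in it. Put
\[
v_i=v|_{B_i},\qquad u_i=A(v_i)-A(v_{i-1}),\qquad T_i=\sum_{j>i}u_j/b_j,\qquad A'=A(v)-A(v_0).
\]
Lemma~\ref{lem:project} gives $\Sigma(v)\leq\Sigma(v_i)+T_i$. Taking $i=0$ and summing by parts, we get
\begin{equation}\label{eq:abel}
D\geq D(v_0)+\sum_{i<l}(b_{i+1}-b_i)T_i.
\end{equation}

\step{1} We bound $A'$ from below on the generic fiber $K'[y]$ over $B_0$. Fix a monomial order refining the weighted degree $|\alpha|$. For $y^\alpha\in B_i$, let $c_i(\alpha)$ be the largest value of $v$ on a polynomial over $K'$, in the $y$-variables of $B_i$, with leading term $y^\alpha$. This function is superadditive and $O(|\alpha|)$. So it has a concave Chebyshev transform \cite{WN14}, and $s_i$ times the mean of $c_i(\alpha)/m$ over $|\alpha|=m$ tends to a limit $\Sigma_i$. Put $\Sigma_0=0$. An element of $B_i$ with leading term $by^\alpha$, where $b\in B_0$, has value at most $v_0(b)+c_i(\alpha)$. Counting as in Lemma~\ref{lem:project}, we find
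\begin{equation}\label{eq:fiber}
\Sigma(v_i)\leq\Sigma(v_0)+\Sigma_i.
\end{equation}
We claim that, with $\eta=1/(4s^2)$,
\begin{equation}\label{eq:mixed}
A'\geq(1-\eta)\Sigma_l+\eta\Sigma_i\qquad(0\leq i\leq l).
\end{equation}

Let $m$ be large and divisible. The valuation $v$ induces a quotient norm on the top-degree parts of the polynomials of degree $m$ in the $y$-variables of $B_i$. Diagonalize it with respect to the monomial lattice. We obtain polynomials whose top-degree parts form a basis of this lattice and whose values add up to $\sum_{|\alpha|=m}c_i(\alpha)$. Let $\Gamma_i$ be the divisor of their homogenized product, scaled to have degree one. Let $\tilde\ff$ be generated by the homogenizations of the $\varphi_j^{e/d_j}$, where $e=\prod d_j$. The boundary
\[
\Delta=\tfrac{\theta+\eta(s-s_i)}e\cdot\tilde\ff+(1-\eta)s\Gamma_l+\eta s_i\Gamma_i
\]
has degree $\sum a_k$. After rescaling $y_0$ by a power of $t$, all these polynomials are integral.

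The restriction of $\Delta$ to $\{t=y_0=0\}$ is log canonical away from the origin, by Lemma~\ref{lem:pair} and (K1). Indeed, $\Gamma_l$ restricts to a basis type divisor, and the additional terms have total degree $\eta s$, hence order at most $\eta s^2S(E)=S(E)/4$ along any $E$. The restriction is then log canonical at the origin because of its degree. By inversion of adjunction and homogeneity, $(t=0)+(y_0=0)+\Delta$ is log canonical on $\Spec\kk'[[t]][y_0,y]$. This gives $A'\geq v(y_0)+v(\Delta)$, an inequality which is unaffected by rescaling $y_0$ and by adding a multiple of $\deg$ to $v$. In the original normalization $v(y_0)=0$ and $v(\tilde\ff)\geq0$. Letting $m\to\infty$ proves \eqref{eq:mixed}.

\step{2} By \eqref{eq:fiber} and \eqref{eq:mixed} for $i=l$, we have $D\geq D(v_0)\geq0$. Moreover
\[
\Sigma_l\geq\Sigma(v)-\Sigma(v_0)\geq A'-D.
\]
So \eqref{eq:mixed} gives $\Sigma_i\leq A'+D/\eta$, and
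\[
T_i\geq\Sigma(v)-\Sigma(v_i)\geq A'-D-\Sigma_i\geq-CD.
\]
Together with \eqref{eq:abel}, this shows $|T_i|\leq CD$, and hence $|u_i|\leq CD$, for all $i$. Since $A(v_0)\geq0$, part (a) follows.

\step{3} We construct $y'$ in decreasing order of degree. Let $Y$ be the set of variables of degree $b=b_l$. Pass to the generic fiber $K'[Y]$ over $B_{l-1}$, and homogenize it, now giving the variables $Y$ degree one. Call the resulting valuation $v^\natural$. If $b\mid d_j$, then $\varphi_j$ gives a form $\psi_j$ of degree $d_j/b$. The forms $\psi_j|_{y_0=0}$ have coefficients in $O$. Their reductions have no common nonzero zero, because $\mu_b$ fixes the $Y$-space and the other $\varphi_j$ vanish on it.

Choose $|Y|$ general combinations $\Psi_i$ of powers of the $\psi_j$ of a common degree. Their restrictions to $y_0=0$ reduce to a regular sequence. The products $y_0^k\Psi^\beta Y^\alpha$, with $\alpha$ in a suitable finite set, form a basis of unit determinant. Hence $\Sigma(v^\natural)\geq-CD$; here we use only that $v(\varphi_j)\geq-CD$. As $A(v^\natural)=u_l$, we get $D(v^\natural)\leq CD$.

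By Proposition~\ref{prop:gain}, $v^\natural$ is within $CD\deg$ of its linear part. That linear part is the Gauss valuation of a polydisc $\rho+\Lambda'$, where $\Lambda'$ is a lattice in the $Y$-space over $K'$. The bounds on the $\psi_j$ show that the vectors in $\Lambda'$ have valuation at least $-CD$. On the other hand,
\[
\val\det\Lambda'\leq\Sigma(v^\natural)\leq u_l\leq CD.
\]
Thus $v$ is within $CD\deg$ of the Gauss valuation of the unit polydisc centered at $\rho$.

In particular, the $Y$-derivatives of $\varphi_j$ have value at least $-CD$. Those of order $d_j/b-1$ are integral linear forms in $Y$ plus elements of $B_{l-1}$. The reductions of these linear forms have no common nonzero zero. So suitable $O$-linear combinations of the derivatives have the form $y'_k=y_k-h_k$ with $h_k\in B_{l-1}$. They satisfy $v(y'_k)\geq-CD$ and the integrality in (c). Hence $v$ is also within $CD\deg$ of the Gauss valuation centered at $h$. If an element of degree at most $d_c$ has value at least $-CD$, the same therefore holds for its coefficients in the $y'_k$.

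The constant coefficients of the $\varphi_j$ lie in $B_{l-1}$ and satisfy the same assumptions at $z=0$. So we can repeat this step down to $B_0$, where Proposition~\ref{prop:gain} finishes the proof.
\end{proof}

\section{Linear sections with Fermat equations}\label{sec:fermat}
From now on $\kk=\bC$. Let $f_j\in(x,y)^2O[x,y]$ reduce to the equations $\bar f_j$ of a smooth weighted complete intersection of our fixed type. Given integers $w_1\leq\dots\leq w_N$, put
\[
z_i=t^{-w_i}x_i,\qquad\Lambda=\{x\in K^N:\val x_i\geq w_i\}.
\]
Let $V_i\subseteq\bC^N$ be spanned by the first $i$ coordinate vectors, so that $t^{w_i}(V_i\otimes O)\subseteq\Lambda$.

\begin{defn}
The lattice $\Lambda$ is \emph{$(M,\nu)$-rich} if the following holds for every subspace $U\subseteq K^N$ of dimension at most $M$. After a finite extension of $K$, there are $e_{ki}\in\Lambda$ ($1\leq k\leq c$, $1\leq i\leq\nu$) such that for $u\in U$,
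\begin{equation}\label{eq:rich}
f_j\Bigl(u+\sum\zeta_{ki}e_{ki},\,y\Bigr)=g_j+\Phi_j(u,y,g_1,\dots,g_{j-1}),\qquad g_k=\sum_i\zeta_{ki}^{d_k},
\end{equation}
where the polynomials $\Phi_j$ are integral with respect to $U\cap O^N$.
\end{defn}

\subsection{Integral diagonalization}
We use Brauer's diagonalization method \cite{Bra45}, keeping track of integrality. Fix $d\geq2$ and put $g=\sum_{i\leq\nu}\xi_i^{d-1}\eta_i$. A \emph{substitution} from size $\nu'$ to size $\nu$ expresses $\xi'$ $O$-linearly in $\xi$ and $\eta'$ $O$-linearly in $\eta$, so that $g(\xi',\eta')=g(\xi,\eta)$.

\begin{lem}\label{lem:diag}
Given $\nu,e,M$, there is $\nu'$ with the following property. For any $M$ bihomogeneous forms in $K[\xi',\eta']$ of total degree at most $e$, some substitution to size $\nu$, over a finite extension of $K$, turns each of them into a scalar multiple of a power of $g$.
\end{lem}
\begin{proof}
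We use induction on $e$. The conclusion persists under further substitutions, so it is enough to treat one form $h$ of bidegree $(\alpha,\beta)$, with $\alpha+\beta=e>0$. Let $m$ be the dimension of the space of such forms in size $\nu$. Split the variables into groups $E_0,\dots,E_m$ of rapidly increasing sizes.

Working from $E_m$ down to $E_0$, apply the induction hypothesis in $E_i$ to all coefficients of $h$, with respect to the other groups, which have degree less than $e$. We can reduce every group to the same large size. Then $h=\sum h_i(E_i)+h_{\rm mix}$. Each multihomogeneous part of $h_{\rm mix}$ involves at least two groups, and is divisible by $g(E_i)$ for each group $E_i$ that it involves.

Write $h_i=gh_i'+h_i''$, with $h_i''$ in a fixed complement of the multiples of $g$ which is defined over $\bC$. Renumber the groups so that $h_0''$ has the largest Gauss valuation. Since $g$ is irreducible, each $E_i$ has a complex point $(p_i,q_i)$ with $g(p_i,q_i)=0$ and $\val h_i(p_i,q_i)=\val h_i''$. Reduce $E_0$ to size $\nu$ so that $h_0'$ becomes a multiple of a power of $g$. Then write
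\[
-h_0''=\sum_{i=1}^mc_i\,\ell_i(\xi)^\alpha\ell_i'(\eta)^\beta,
\]
with complex linear forms $\ell_i,\ell_i'$ and $\val c_i\geq\val h_i(p_i,q_i)$. Choose integral $\lambda_i$ with $\lambda_i^eh_i(p_i,q_i)=c_i$, and substitute $(\lambda_i\ell_i(\xi)p_i,\lambda_i\ell_i'(\eta)q_i)$ in $E_i$ for $i\geq1$. This kills $g(E_i)$ and $h_{\rm mix}$, and it cancels $h_0''$.
\end{proof}

\begin{prop}\label{prop:rich}
Given $M,\nu$, there is $M'\geq1$, independent of $N$, such that $\Lambda$ is $(M,\nu)$-rich whenever $w_i+w_{i'}=0$ for some $i\leq i'$ with $i+i'=N+M'$.
\end{prop}
\begin{proof}
Fix $j$, put $d=d_j$, and fix a size $\nu'$. In the next three paragraphs, $k$ runs over the indices with $d_k=d$, and we set $y=0$.

We claim that, for large $M'$ and general $p_1,\dots,p_{\nu'}\in V_i$, the coefficients in $\xi$ of the linear forms $d\bar f_k(\sum\xi_lp_l)|_{V_{i'}}$ are linearly independent. We follow Birch's dimension count \cite{Bir62}. A fixed nontrivial linear relation among these coefficients defines a closed cone in $V_i^{\nu'}$. On a general diagonal $\{p_l=c_lp\}\cong V_i$, it says that $d\bar f(p)|_{V_{i'}}=0$ for a nontrivial combination $\bar f$ of the $\bar f_k$.

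By smoothness, the remaining $N-i'+s$ partial derivatives of $\bar f$ and the $c$ equations cut this set down to the origin. Since $N-i'=i-M'$, the cone has codimension at least $M'-s-c$. The relations vary in a space of dimension independent of $M'$, which proves the claim.

Solving linear equations over $O$, we find $q_1,\dots,q_{\nu'}\in V_{i'}\otimes O$ such that the part of bidegree $(d-1,1)$ of $f_k(\sum\xi_lp_l+\sum\eta_lq_l)$ is $\delta_{jk}\,g(\xi,\eta)$.

Choose such a block of vectors for each $j$, with rapidly increasing sizes. Evaluate all the $f_k$ at $(u+\text{all blocks},y)$. Working from the last block to the first, apply Lemma~\ref{lem:diag} to the bihomogeneous parts of all coefficients with respect to the other variables. Then $f_j$ becomes a polynomial in $u$, $y$ and the forms $g$ of the blocks. It is integral for $U\cap O^N$, since all substitutions are integral. Among the blocks of degree $d_j$ only the $j$-th occurs, and its coefficient is $1$.

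Finally, let $p_l,q_l$ be the resulting vectors of a block of degree $d$. The vectors $t^{w_i}p_l+t^{w_{i'}}q_l$ lie in $\Lambda$, and on their span $g$ becomes $t^{(d-2)w_i}\sum\zeta_l^d$. As $w_i\leq0$, integral multiples of these vectors satisfy \eqref{eq:rich}.
\end{proof}

\subsection{Restricting a valuation}
\begin{prop}\label{prop:key}
Fix $\kappa$ and $M_0$. There are $M,\nu,C$ such that the following holds for large $N$. Let $v$ be a model valuation on $R=K[z,y]/(f)$ such that the $z_i$ are orthonormal and their residues have transcendence degree at least $N-\kappa$. Assume that $\Lambda$ is $(M,\nu)$-rich, and put $D=D(v)$. Then:
\begin{itemize}
\item[(a)] $D\geq0$ and $A(v)\geq-CD$. If $D=0$, then $v(y_k)\geq0$ for all $k$.
\item[(b)] Let $U_0\subseteq K^N$ have dimension at most $M_0$. There are a triangular modification $\varphi$ of $f|_{U_0}$ and a graded change of variables $y\mapsto y'$, both integral for $U_0\cap O^N$, with the following property. In the variables $y'$ and the coordinates given by a basis of $U_0\cap\Lambda$, all coefficients of the $\varphi_j$ have valuation at least $-CD$.
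\end{itemize}
\end{prop}
\begin{proof}
Let $Y\subseteq\Lambda/t\Lambda$ be the closure of $\bar z(E)$. It is a nondegenerate irreducible cone of codimension at most $\kappa$. A general subspace $\bar U_1$ of dimension $\kappa+2$ meets $Y$ in an irreducible cone which spans $\bar U_1$. Choose a general $e\in E$ over a general point of this intersection. Then $E\to Y$ is smooth at $e$, and $\bar U_1$ is transversal to $Y$ at $\bar z(e)$. Lift $\bar U_1$ to $U_1\subseteq K^N$, put $U=U_0+U_1$, and choose $e_{ki}$ as in \eqref{eq:rich}.

We may assume that the $e_{ki}$ and a basis of $U\cap\Lambda$ are independent modulo $t\Lambda$. To arrange this, let $U'$ be the span of all vectors chosen so far. The identities
\[
f_j(u'+\zeta e',y)=f_j(u',y)\qquad(u'\in U')
\]
are boundedly many homogeneous equations on $e'$. For large $N$, they have a primitive solution in a complement of $U'\cap\Lambda$ in $\Lambda$. Choose such vectors successively, and add one to each $e_{ki}$.

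Let $L=U\oplus\bigoplus Ke_{ki}$. Define $\varphi_j=\Phi_j(u,y,-\varphi_1,\dots,-\varphi_{j-1})$ recursively. Since $\Phi_j(u,y,0)=f_j(u,y)$, the $\varphi_j$ form an integral triangular modification of $f|_U$. Likewise, the $g_j+\varphi_j$ form a triangular modification of $f|_L$. So the quotient of $R$ defined by $L$ is
\[
R_L=B[\zeta]/(g_1+\varphi_1,\dots,g_c+\varphi_c),\qquad B=K[U][y].
\]
It is a domain when $\nu\geq3$.

Lemma~\ref{lem:restrict}, applied at $e$, gives a valuation $v_L$ on $R_L$ with $A(v_L)=A(v)$ and $D(v_L)\leq D$. We have $v_L(y_k)=v(y_k)$ because $e$ is general. The germ of $Y\cap\bar L$ at $\bar z(e)$ has codimension at most $\kappa$ in $\bar L$. It spans $\bar L$, since its span contains both $\bar U_1$ and its tangent space. Hence the coordinates on $L$ are orthonormal for $v_L$. Moreover, the residues of any subset of them fall short of algebraic independence by at most $\kappa$.

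We now apply Proposition~\ref{prop:discard} once for each equation. Its number $k$ is at most $\kappa+s$ each time, so $\nu=(2d_c+1)(\kappa+s+1)$ suffices. The restriction $v_B$ of $v_L$ to $B$ satisfies $A(v_B)\leq A(v)$ and $D(v_B)\leq D$. Also $v_B(\varphi_j)=v_L(g_j)\geq0$. Both assertions now follow from Proposition~\ref{prop:weighted}.
\end{proof}

\section{K-stability of weighted complete intersections}\label{sec:stab}
Fix a type other than that of a projective space or a quadric. Let $\cX$ be a family of smooth weighted complete intersections of this type over a germ of a smooth curve, with central fiber $X$. Let $\cX'$ be a $\bQ$-Gorenstein family of $\bQ$-Fano varieties with the same generic fiber, and with central fiber $X'$. We base change to $O$.

The closure of $H$ is $\bQ$-Cartier on $\cX'$, since it is proportional to $-K_{\cX'}$. Fix a linear form $\ell$ and put $v(g)=\ord_{X'}(g/\ell^{\deg g})$ for homogeneous $g$. This defines a model valuation on $R=K[x,y]/(f)$. We consider the condition
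\begin{equation}\label{eq:ding}
(n+1)A_x(v)\leq r\Sigma_x(v).
\end{equation}
It is unchanged when a multiple of $\deg$ is added to $v$.

\begin{thm}\label{thm:rigid}
Fix $C_0$, and let $n$ be sufficiently large. If $\delta(X',H)\geq n-C_0$ and \eqref{eq:ding} holds, then $\cX\dashrightarrow\cX'$ is an isomorphism.
\end{thm}

\subsection{Consequences of the stability of the second filling}
\begin{lem}[cf. \cite{BX19}]\label{lem:ding}
Condition \eqref{eq:ding} holds if $X'$ is K-semistable. It also holds if $\cX$ is trivial and $\cX'$ is a test configuration as in \textup{(K3)}.
\end{lem}
\begin{proof}
Let $v_X$ be the Gauss valuation of $\cX$. Choose a $v$-orthonormal basis $g_i$ of $R_m$ which is compatible with $v_X$, and let $S_m$ be the mean of $-v_X(g_i)/m$. These numbers have a limit $S$ by \cite{BC11}, and $\Sigma_x(v)=(n+1)S$. For a special test configuration, $A_x(v)-rS$ is a positive multiple of $A_X(E)-rS_H(E)$. This proves the second claim.

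For the first, let $\rho<r$, let $m$ be large and divisible, and let $\Gamma$ be the mean of the divisors $\frac1m\operatorname{div}g_i$ on $\cX'$. It restricts to a basis type divisor on $X'$. By (K1) and inversion of adjunction, $(\cX',X'+\rho\Gamma)$ is log canonical. Define $\lambda$ by $\ord_X(\operatorname{div}_{\cX'}\ell)=v_X(\ell)+\lambda$. Then $\ord_X\Gamma=\lambda-S_m$. Contract $\Omega/\ell^r$ with the Euler field and use the result to compute canonical divisors. This gives $A_{\cX',X'}(\ord_X)=r\lambda-A_x(v)$. Hence $r\lambda-A_x(v)\geq\rho(\lambda-S_m)$. Let $m\to\infty$ and $\rho\to r$.
\end{proof}

The next lemma is a relative version of K.~Fujita's volume bound \cite{Fuj18}. As in \cite{LM09}, \cite{BC11} and \cite[Theorem 1.3]{Pen25}, we choose a Newton--Okounkov body on which a given valuation becomes a linear function.

\begin{lem}\label{lem:defect}
Fix $C_0$. If $\delta(X',H)\geq n-C_0$ and $n$ is large, then $\bar R_1$ generates a ring of dimension at least $N-\kappa$, where $\kappa$ depends only on $C_0$.
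\end{lem}
\begin{proof}
Let $Y\subseteq\bP^{N-1}$ be the image of the rational map on $X'$ given by $\bar R_1$. Put $k=\dim Y\geq1$ and $\vartheta=(\deg Y)^{1/k}$. Since $Y$ is nondegenerate, $\deg Y\geq N-k$. So it suffices to bound $\deg Y$.

At a general point of $X'$, choose local coordinates of which the first $k$ come from $Y$. Let $F$ be the divisor obtained by blowing up the fiber through this point, so that $A_{X'}(F)=k$. Write exponents as $(\alpha,\beta)\in\bR^k\times\bR^{n-k}$, and order them first by $|\alpha|=\sum\alpha_i$. Then $S_H(F)$ is the mean of $|\alpha|$ on the Newton--Okounkov body $\Delta$ of $H$. Moreover $\Delta\supseteq\Delta_Y\times\{0\}$, where $\Delta_Y$ is a body for $\cO_Y(1)$ and has volume $\vartheta^k/k!$.

Put the probability measure proportional to $e^{-m}$ on the cone $\bigcup_{m\geq0}\{m\}\times m\Delta$. The mean of $|\alpha|$ is then $(n+1)S_H(F)$. The density $\pi$ of $\alpha$ satisfies $\pi(\alpha+h\alpha')\geq e^{-h}\pi(\alpha)$ for $\alpha'\in\Delta_Y$ and $h\geq0$. Define $\varrho(u)$ by $\vol\{\pi\geq e^{-u}\}=\varrho(u)^k/k!$. By the Brunn--Minkowski inequality, $\varrho(u+h)\geq\varrho(u)+h\vartheta$ whenever $\varrho(u)>0$.

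Among subsets of $\bR^k_{\geq0}$ of given volume, the integral of $|\alpha|$ is smallest on a simplex $\{|\alpha|\leq\varrho\}$. Integrating by parts, we obtain
\[
(n+1)S_H(F)\geq\frac k{(k+1)!}\int_\bR e^{-u}\varrho^{k+1}du\geq\frac{k\vartheta}{k!}\int_\bR e^{-u}\varrho^kdu=k\vartheta.
\]
Therefore $\deg Y\leq\bigl(\frac{n+1}{n-C_0}\bigr)^n$, which is bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
After an $O$-linear change of the $x_i$, the forms $z_i=t^{-w_i}x_i$ are orthonormal for $v$, with $w_1\leq\dots\leq w_N$. Adding a multiple of $\deg$ to $v$, we can shift all the $w_i$ by any rational number. Put $W=\sum w_i$, and compute $A=A(v)$ and $D=D(v)$ in the variables $z$. By \eqref{eq:scale}, condition \eqref{eq:ding} becomes
\begin{equation}\label{eq:star}
\sigma(A+W)+rD\leq0.
\end{equation}
Take $\kappa$ from Lemma~\ref{lem:defect}, put $M_0=1+c\dim\bC[y]_{\leq d_c}$, and take $M,\nu$ from Proposition~\ref{prop:key}. If $\Lambda$ is $(M,\nu)$-rich and $N$ is large, then \eqref{eq:star} and Proposition~\ref{prop:key}(a) give
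\begin{equation}\label{eq:small}
W\leq0\qquad\text{and}\qquad0\leq D\leq C|W|/N.
\end{equation}

\step{1} If $d_c\geq3$, then all the $w_i$ are equal.

Take $M'$ from Proposition~\ref{prop:rich}, and shift the weights so that
\begin{equation}\label{eq:pairs}
\min_{M'\leq i\leq N}(w_i+w_{N+M'-i})=0.
\end{equation}
Then $\Lambda$ is rich. Put $a=-w_1\geq0$. Summing \eqref{eq:pairs} gives $W\geq-M'a$. If $a=0$, then $W\leq0$ forces $w=0$. So suppose $a>0$. Let $\epsilon$ be the number $CD$ in Proposition~\ref{prop:key}(b). By \eqref{eq:small}, $\epsilon\leq Ca/N$. We claim that
\begin{equation}\label{eq:hall}
w_k<-\epsilon\quad\Longrightarrow\quad2k\leq N\ \text{ and }\ w_{N+1-k}\geq-2w_k-\epsilon.
\end{equation}

Let $l\geq k$ be the largest index with $2w_k+w_l<-\epsilon$, and let $0\neq p\in V_k$. The map
\[
V_l\to\bC[y]^c,\qquad q\mapsto(\partial_q\bar f_j(p,y))_j
\]
has rank less than $M_0$. Choose a subspace $U_0\subseteq V_l$ of dimension at most $M_0$ which contains $p$ and has the same image. Apply Proposition~\ref{prop:key}(b) to $U_0\otimes K$.

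The vectors $t^{w_k}p$ and $t^{w_l}q$, for $q\in U_0$, lie in $\Lambda$. So at the point $(p,y'=0)$ we have
\begin{gather*}
\val\varphi_j\geq-\epsilon-d_jw_k>0,\qquad
\val\partial_{y'_i}\varphi_c\geq-\epsilon-w_k>0,\\
\val\partial_q\varphi_c\geq-\epsilon-(d_c-1)w_k-w_l>0.
\end{gather*}
The second inequality uses that $\varphi_c$ has no linear terms. The reduction of this point is therefore a point of $X$ over $[p]$ at which $d\bar f$ is not surjective on $U_0\oplus\bC^s$. By the choice of $U_0$, it is not surjective on $V_l\oplus\bC^s$ either. Since $p$ was arbitrary, Lemma~\ref{lem:zak} gives $k\leq N-l$. This proves \eqref{eq:hall}.

Let $k_0$ be the number of indices with $w_k<-\epsilon$. For large $N$ we have $k_0\geq1$. By \eqref{eq:hall}, the first $k_0$ and the last $k_0$ weights have sum at least $a-\epsilon$. By \eqref{eq:pairs}, the weights with indices in $[k_0+M',N-k_0]$ have nonnegative sum. Fewer than $M'$ weights remain, and each is at least $-\epsilon$. Hence $W\geq a-M'\epsilon>0$ for large $N$, which contradicts \eqref{eq:small}.

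\step{2} If $d_c=2$, then all the $w_i$ are equal.

Here $s=0$ and $c\geq2$. Suppose that the $w_i$ are not all equal, and shift them so that $W=0$. Let $-b$ be the least valuation of a value of some $f_j$ on $\Lambda$.

We have $b>0$. Otherwise the $\bar f_j$ involve only monomials of nonnegative weight. A general combination of them is nondegenerate, so expanding its determinant shows that the weights are symmetric about $0$. Let $k$ be the multiplicity of $w_1<0$. Then $\bP(V_k)\subseteq X$, and along it $d\bar f$ has rank at most one on $V_{N-k+1}$. This contradicts Lemma~\ref{lem:zak}.

Let $f$ be a primitive $O$-linear combination of the $f_j$, and let $k$ be the corank of $\bar f$. The space $\bP(\ker\bar f)$ is disjoint from $X$. So $k\leq c$, and a general combination $f'$ has nondegenerate reduction on $\ker\bar f$. The coefficient of $\tau^k$ in $\det(f+\tau f')$ is then a unit. Since $W=0$, this also holds in the coordinates $z$. Let $e_1\leq\dots\leq e_N$ be the valuations of the elementary divisors of $f$ on $\Lambda$. Expanding that coefficient in minors gives $e_1+\dots+e_{N-k}\leq kb$. Since $e_i\geq-b$, we find
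\[
e_{2M_1+1}\leq\gamma:=\frac{(c+2M_1)b}{N-c-2M_1},\qquad\text{where }M_1=c(M+c\nu+c).
\]
Hence $f$ takes a value of valuation at most $\gamma$ on $\Lambda\cap U'$, for every subspace $U'$ of codimension at most $M_1$. Now subtract $\gamma/2$ from all the weights, so that this bound becomes $0$.

The new lattice is $(M,\nu)$-rich. Indeed, given $U$, choose $p_1,\dots,p_c\in\Lambda$ successively. Take $p_i$ orthogonal to $U$ and to its predecessors for all the quadrics, and such that $(f_j(p_i))_j\in K^c$ has least possible valuation modulo the span of the previous values. Each minimum is at most $0$. In a basis of $O^c$ adapted to the resulting flag, the matrix of values is triangular, and each diagonal entry divides its row. So the $O$-span of the values contains $O^c$. An integral combination of the $p_i$ therefore realizes any standard basis vector of $O^c$. Add this vector to $U$ and repeat, to obtain all the vectors in \eqref{eq:rich}.

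Now $W=-N\gamma/2$, so $D\leq Cb/N$ by \eqref{eq:small}. Apply Proposition~\ref{prop:key}(b) to a line containing a vector of $\Lambda$ on which some $f_j$ has valuation at most $-b$. It gives $b\leq CD$, which is impossible for large $N$.

\step{3} We may now assume that $w=0$. Then $\Lambda$ is rich by Proposition~\ref{prop:rich}, and $D=0$ by \eqref{eq:small}. Proposition~\ref{prop:key}(a) and \eqref{eq:star} give $v(y_k)\geq0$ and $A=0$. Thus $v$ has a center on the punctured cone over $\cX$, which is smooth over $O$, and $v$ has log discrepancy zero with respect to its special fiber. So $v$ is the order along that fiber. Hence $\cX\dashrightarrow\cX'$ is an isomorphism in codimension one. Both families are anticanonically polarized, so it is an isomorphism. \qed

\subsection{Proof of Theorem~\ref{main:wci}}
\begin{lem}\label{lem:start}
There is $C_0$ such that, for large $n$, a general smooth weighted complete intersection of our type satisfies $\delta(X,H)\geq n-C_0$.
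\end{lem}
\begin{proof}
Choose $c$ disjoint blocks $x_{j1},\dots,x_{jN'}$ of variables, where $N'=\lfloor(N-2)/c\rfloor$. Let $X_1$ be defined by $\sum_ix_{ji}^{d_j}=0$ for $1\leq j\leq c$. It is a $\bQ$-Gorenstein klt degeneration of our family. By (K2), it suffices to treat $X_1$.

Put $u_{ji}=x_{ji}^{d_j}$. This defines a Galois cover from $X_1$ to a weighted projective space $\bP$. Two variables of degree one lie outside the blocks, so the cover is branched in codimension one only along the divisors $u_{ji}=0$, with index $d_j$. Omitting one $u_{ji}$ from each block gives a system of coordinates on $\bP$.

Let $\lambda=(d_c-1)/(N'-1)$, and give each coordinate hyperplane of degree $e$ the coefficient $1-(1-\lambda)/e$. The resulting pair is a quotient of $(\bP^n,\lambda\sum_{i=0}^nH_i)$, where the $H_i$ are the coordinate hyperplanes. So it is K-semistable by (K5). The average of these boundaries over all omissions is again K-semistable, since they have the same class. Its coefficient along $u_{ji}=0$ is
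\[
\Bigl(1-\frac1{N'}\Bigr)\Bigl(1-\frac{1-\lambda}{d_j}\Bigr)\geq1-\frac1{d_j}.
\]
By (K5), its crepant pullback is a K-semistable pair $(X_1,\Delta)$ with $\Delta\geq0$ and $-(K_{X_1}+\Delta)\sim_\bQ(1-\lambda)(n+1)H$. Therefore $\delta(X_1,H)\geq(1-\lambda)(n+1)\geq n-C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:wci}]
Enlarge $C_0$ so that $r\geq n-C_0$. Let $X$ be a smooth member with $\delta(X,H)\geq n-C_0$. If $X$ were not K-stable, the test configuration in (K3) would be trivial by Lemma~\ref{lem:ding} and Theorem~\ref{thm:rigid}. So $X$ is K-stable. This applies to the general member, by Lemma~\ref{lem:start}, and to every K-semistable member.

Any smooth member $X$ is the central fiber of a family $\cX$ whose other fibers are general members. By (K4), after a finite base change there is a filling $\cX'$ with K-semistable central fiber. Lemma~\ref{lem:ding} and Theorem~\ref{thm:rigid} give $\cX\cong\cX'$. Hence $X$ is K-semistable, and therefore K-stable.
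\end{proof}

\section{Fano manifolds of fixed coindex}\label{sec:structure}
Let $X$ be a Fano manifold of coindex $\sigma$ and large dimension $n$, with $-K_X\sim rH$. In this section constants depend only on $\sigma$.

\subsection{Bounding the Hilbert function}
Since $r>n/2+1$, the manifold $X$ has Picard number one \cite{Wis90}, and its minimal rational curves have $H$-degree one. Call them lines. Let $\cC\subseteq T_xX$ be the cone of their tangent vectors at a general point $x$, and let $\fg_1$ be its linear span. We use the following facts from the theory of Hwang and Mok \cite{HM98}, \cite[Sections 1--2]{Hwa01}.
\begin{itemize}
\item A general line is immersed, and $\cC$ has pure dimension $r-1=n-\sigma$.
\item The distribution defined by the spaces $\fg_1$ lies in no proper integrable distribution.
\item Its Frobenius bracket satisfies $[v,w]=0$ for general $v\in\cC$ and all $w\in T_v\cC$.
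\end{itemize}
Thus the symbol algebra $\fg=\fg_1\oplus\fg_2\oplus\cdots$ of the distribution at $x$ is an $n$-dimensional graded nilpotent Lie algebra generated by $\fg_1$.

\begin{prop}\label{prop:hilbert}
We have $h^0(X,mH)\leq C\binom{m+n}n$ for all $m\geq0$.
\end{prop}
\begin{proof}
A general $v\in\cC$ extends to a local vector field $\xi$ whose integral curves are lines. On a line, the sections of $mH$ are polynomials of degree at most $m$. So in a local trivialization they are all killed by one operator $\xi^{m+1}+\sum_{i\leq m}c_i\xi^i$. Filter differential operators by the number of vector fields from the distribution needed to write them. The associated graded algebra at $x$ is a quotient of the enveloping algebra $U(\fg)$. A section is determined by its jet at $x$, so
\begin{equation}\label{eq:env}
h^0(X,mH)\leq\dim U(\fg)\Big/\sum_{v\in\cC}U(\fg)v^{m+1}.
\end{equation}

A linear functional on $\fg_2$ defines a two-form on $\fg_1$. Its contraction with the Euler field vanishes on $\cC$. Taking the exterior derivative, the two-form vanishes on $T_v\cC$, so it has rank at most $2\sigma$. Since $\dim\fg_2\leq\sigma$, the central subspace $\fc=\{u\in\fg_1:[u,\fg_1]=0\}$ has codimension at most $2\sigma^2$ in $\fg_1$.

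Let $\fg_1'\subseteq\fg_1$ be a general subspace of dimension $2\sigma^2+\sigma+2$. Choose a complement $\fc'\subseteq\fc$ of it. Then $\fg=\fg'\oplus\fc'$, where $\fg'$ is generated by $\fg_1'$ and $e=\dim\fg'\leq C$. The space $\fg_1'$ is spanned by points $v_i\in\cC\cap\fg_1'$ at which the intersection is transversal. Indeed, by Bertini's theorem, such points on a component $\cC_\alpha$ span $\langle\cC_\alpha\rangle\cap\fg_1'$. At most $\sigma+1$ components are needed to span $\fg_1$. Their annihilators span a space of dimension at most $\sigma(\sigma+1)$, which injects into $(\fg_1')^*$.

Dilating $\fc'$ is an automorphism of $\fg$. By transversality, every point of $v_i+\fc'$ is a limit of points on the dilates of $\cC$. By semicontinuity in each degree, we may replace $\cC$ by $\bigcup(v_i+\fc')$ in \eqref{eq:env}. The new left ideal contains $v_i^{m+1-k}\Sym^k\fc'$ for $0\leq k\leq m+1$. Hence
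\[
h^0(X,mH)\leq\sum_{j=0}^m\dim\Sym^{m-j}\fc'\cdot\dim Q_j,\qquad Q_j=U(\fg')\Big/\sum_iU(\fg')v_i^{j+1}.
\]

We bound $\dim Q_j$ by the multiplicity argument of Nadel \cite{Nad91}. The graded dual of $Q_j$ consists of the polynomial functions on $G'=\exp\fg'$ which have degree at most $j$ on every coset $g\exp(\bC v_i)$. This space is stable under right-invariant vector fields. So a member with multiplicity at least $\mu$ at $g$ has multiplicity at least $\mu-j$ along $g\exp(\bC v_i)$. A product of $e$ of the subgroups $\exp(\bC v_i)$ is dense in $G'$. Thus a nonzero member has multiplicity at most $ej$ at the identity, and
\[
\dim Q_j\leq\binom{ej+e}e\leq e^e\binom{j+e}e.
\]
Since $\dim\fc'=n-e$, summing gives $h^0(X,mH)\leq e^e\binom{m+n}n$.
\end{proof}

\begin{lem}\label{lem:base}
We have $H^n\leq C$ and $\dim\Bs|H|\leq C$.
\end{lem}
\begin{proof}
By Kodaira vanishing, $h(\tau)=(1-\tau)^{n+1}\sum_mh^0(X,mH)\tau^m$ is a polynomial of degree at most $\sigma$. Proposition~\ref{prop:hilbert} gives $0\leq h\leq C$ on $[0,1]$, so its coefficients are bounded. Thus $H^n=h(1)\leq C$ and $h^0(X,H)=n+1+h'(0)\geq n-C$.

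Suppose that $\Bs|H|$ is nonempty, of codimension $k$. Let $M$ be the moving part of $|H|$ on a resolution, and put $\mu_i=M^i\cdot H^{n-i}$. These integers are nonincreasing, and they are log-concave by the Khovanskii--Teissier inequalities. Since $\mu_k<\mu_0$, they decrease strictly from $i=k$ until they vanish. So $\mu_i=0$ for $i\geq k+H^n$.

The image $Y$ of the map given by $|H|$ satisfies
\[
H^n\geq\mu_{\dim Y}\geq\deg Y\geq h^0(X,H)-\dim Y.
\]
Therefore $n-C\leq\dim Y<k+H^n$.
\end{proof}

\subsection{Proof of Theorem~\ref{main:structure} and Theorem~\ref{main}}
\begin{proof}[Proof of Theorem~\ref{main:structure}]
We first cut $X$ down to bounded dimension, as in Ambro's construction of ladders \cite{Amb99}. Let $\fb$ be the base ideal of $|H|$, let $b\geq0$ be the bound on $\dim\Bs|H|$ from Lemma~\ref{lem:base}, and put $k=r-b-2$. Let $Z$ be the subscheme defined by the multiplier ideal of $\fb^k$. Nadel vanishing gives $\chi(\cO_Z(-jH))=0$ for $1\leq j\leq b+1$. Since $\dim Z\leq b$, the scheme $Z$ is empty. By adjunction, the intersection $X_k$ of $k$ general members $\ell_i=0$ of $|H|$ is a klt Fano variety. Its dimension is $\sigma+b+1$.

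By effective base point freeness \cite{Kol93}, $m_0H|_{X_k}$ is free for a bounded $m_0$. The ring $R=\bigoplus H^0(X,mH)$ is Cohen--Macaulay. So it is a free module over the polynomial ring generated by the $\ell_i$ and $\sigma+b+2$ elements of degree $m_0$. A basis has generating function $h(\tau)(1+\dots+\tau^{m_0-1})^{\sigma+b+2}$. The multiplication table of this basis shows that a minimal presentation $R=\bC[x,y]/I$ has boundedly many generators $y$ of degree greater than one, and boundedly many relations, all of bounded degree.

We conclude by the argument of Erman, Sam and Snowden \cite{ESS21}. Expand the relations in $y$. By the theorem of Ananyan and Hochster \cite{AH20}, their coefficients lie in a subalgebra $\bC[g]\subseteq\bC[x]$ generated by a regular sequence of boundedly many forms. So $I$ is extended from an ideal $I_0\subseteq\bC[g,y]$, and
\[
\Spec R\to\Spec\bC[g,y]/I_0
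\]
is flat. For large $n$, the fiber over the origin contains a nonzero point, at which $\Spec R$ is smooth. Regularity descends along flat local maps, so $\bC[g,y]/I_0$ is regular at the origin. Hence $I_0$, and then $I$, is generated by a regular sequence. Thus $X$ is a smooth weighted complete intersection of bounded type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Projective spaces and quadrics are K\"ahler--Einstein. If $\sigma\geq2$ and $n$ is large, then $X$ is K-stable by Theorems~\ref{main:structure} and~\ref{main:wci}. It admits a K\"ahler--Einstein metric by \cite{CDS15,Tia15}. Finally, Fano manifolds of dimension less than $n_0(\sigma)$ form finitely many deformation families \cite{KMM92}.
\end{proof}

\end{document}
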